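\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{model}[theorem]{Model}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}[theorem]{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}

\title{Learning Recurrent Neural Networks from a Single Trajectory}
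\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Recurrent neural networks are the basic nonlinear model of a dynamical system with a hidden state. Albertini and Sontag showed in 1993 that the input-output behavior of a generic network determines its weights, but for the standard activations no efficient algorithm was known to find them unless the state is observed. We give the first polynomial time algorithm. It recovers the weights of a network of $\tanh$, ReLU or unknown sigmoidal neurons from one trajectory driven by Gaussian inputs. The output can be a single noisy number, there can be polynomially more neurons than inputs, and the disturbances can depend adversarially on the past. We assume quantitative forms of observability and controllability, and that the neurons are not saturated. We do not assume contraction, fading memory or mixing. The algorithm uses the fresh randomness in each input to build nearly unbiased measurements of the hidden state. We also prove that none of the three assumptions can be dropped.
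\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

A recurrent neural network is a linear dynamical system with a nonlinearity in the loop. It has a hidden state $x_t\in\R^n$, receives a known input $u_t\in\R^p$, and produces an observation $y_t\in\R^m$:
\begin{equation}\label{eq:rnn}
\begin{split}
x_{t+1}&=A\,\sigma(x_t+Bu_t)+w_t,\\
y_t&=C\,\sigma(x_t+Bu_t)+z_t.
\end{split}
\end{equation}
The activation $\sigma$ acts separately on each coordinate, or \emph{neuron}. The terms $w_t$ and $z_t$ are disturbances, and $w_t$ includes the bias. In terms of the activities $a_t=\sigma(x_t+Bu_t)$, this is the familiar recursion $a_{t+1}=\sigma(Aa_t+Bu_{t+1}+w_t)$.

These networks are a standard state space model in machine learning \cite{Elm90}, neuroscience \cite{SCS88} and control \cite{AS94}. Much of their appeal comes from behavior that linear systems lack. They can have many isolated attractors, store information in the presence of noise, and be chaotic.

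\emph{Can the weights be learned from the inputs and outputs?} For linear systems, Bakshi, Liu, Moitra and Yau \cite{BLMY23} gave a polynomial time algorithm that uses one trajectory and needs only observability, controllability and marginal stability. For recurrent networks, Albertini and Sontag \cite{AS93a,AS93b} proved that, under genericity conditions, the exact input-output map determines the weights up to relabeling the neurons and changing their signs. This uniqueness theorem gives neither a sample bound nor an efficient algorithm. Our goal is to provide both.

\subsection{Previous Work}

To our knowledge, each earlier efficient algorithm for systems like \eqref{eq:rnn} has at least one of the following limitations.

\begin{itemize}
\item[(1)] \textbf{The state is observed.} Most finite-sample results for nonlinear identification give the learner the sequence of states \cite{Oym19,BR20,FRS20,KNJN21,MGDL26}. Learning $A$ is then a regression problem with dependent covariates.

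\item[(2)] \textbf{The nonlinearity is a polynomial.} The closest work to ours is that of Sedghi and Anandkumar \cite{SA16}, who use tensor decomposition to learn networks with a hidden state. They require polynomial activations, rank conditions, and spectral norm bounds on the weights that keep the state bounded and make the moments concentrate. There are also algorithms for multilinear and bilinear systems \cite{RLP19,SJS26}.

\item[(3)] \textbf{The guarantee is only for prediction.} Contractive networks are close to feedforward networks \cite{MH19}. Dogariu, Brahmbhatt and Hazan \cite{DBH25} predict the outputs of nonexpansive systems, and Allen-Zhu and Li \cite{AL19} show that wide recurrent networks learn certain smooth functions of the inputs. These results do not recover the dynamics.
\end{itemize}

The difficulty is already visible in the simplest statistic. In a linear system, the correlation of $y_{t+k}$ with $u_t$ is the Markov parameter $CA^{k-1}B$. In \eqref{eq:rnn}, it is the expectation of a product of Jacobians along the hidden trajectory. This depends on the law of the hidden states, which has no closed form and need not converge in polynomial time. For example, take $\sigma=\tanh$, $B=I$, $w_t=0$, and let every entry of $A$ be $10/n$. By Hoeffding's inequality, once the average activity exceeds $1/2$ it stays there for $e^{\Omega(n)}$ steps with high probability, and the same is true below $-1/2$. This leads to the question:

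\begin{quote}
\centering
\textit{Can a high-dimensional recurrent network be identified in polynomial time when its state is hidden and its dynamics need not forget the past?}
\end{quote}

\subsection{Our Assumptions}\label{sec:informal}

We make three structural assumptions, stated formally in Section~\ref{sec:setup}.

\paragraph{Observability and Controllability.}
A neuron that cannot influence the output cannot be learned. We ask that each neuron reach some output along a path of at most $s$ edges whose weights have magnitude at least $\gamma$. A generic readout has $s=1$, even if $m=1$.

We also ask that the input act differently on different neurons. Let $b_1,\dots,b_n$ be the normalized rows of $B$. We require the matrix
\[
Q_\ell=\begin{bmatrix}b_1^{\otimes\ell}&\cdots&b_n^{\otimes\ell}\end{bmatrix}
\]
to have least singular value at least $1/\kappa$ for some $\ell$. A generic $B$ gives full column rank whenever $n\le\binom{p+\ell-1}{\ell}$. These are quantitative counterparts of two conditions of Albertini and Sontag \cite{AS94}: that $\ker C$ contains no nonzero $A$-invariant coordinate subspace, and that the rows of $B$ are nonzero and distinct up to sign.

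\paragraph{Non-Saturation.}
If the state of a neuron is much larger than its input, then the input almost never moves it across its threshold. We ask that each state coordinate have sub-Gaussian tails \emph{on average over time}, at a scale of at most $\Lambda$ times that of its input. For bounded activations and sub-Gaussian noise, this holds whenever $A$ has bounded \emph{width} $\max_i\sum_j|A_{ij}|$. The width can be any constant, so the example above is included. The condition also holds for dense contractive $\tanh$ networks and for inhibitory ReLU networks of bounded width (Lemma~\ref{lem:examples}).

\paragraph{Inputs and Disturbances.}
The inputs are independent standard Gaussians. The disturbances need only have bounded second moments. They need not be independent or centered, and an adversary who sees the hidden state and the whole past may choose their means.

\subsection{Our Results}

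We never compute or approximate the law of the hidden state. Instead, we multiply the output by suitable functions of the recent inputs, and obtain a sequence that can replace a coordinate of $x_t$ in correlations with earlier inputs. This gives our main result.

\begin{theorem}[Efficiently Learning a Recurrent Network, informal Theorem~\ref{thm:main}]
Fix $s,\ell$ and $\Lambda$. Consider a network of $\tanh$, ReLU or unknown sigmoidal neurons that satisfies the assumptions of Section~\ref{sec:setup}. From one trajectory of length $\poly(n,m,p,\kappa,1/\gamma,1/\epsilon)$, a polynomial time algorithm finds $\hat A,\hat B,\hat C$ such that, with probability $9/10$,
\[
\norm{\hat A-UAU^\top}\le\epsilon,\qquad \norm{\hat B-UB}\le\epsilon,\qquad \norm{\hat C-CU^\top}\le\epsilon
\]
for a signed permutation matrix $U$. A constant bias is recovered as well.
\end{theorem}

The matrix $U$ accounts for the symmetries of the model. Here are three consequences.

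\begin{itemize}
\item \textbf{Smoothed networks.} Take any $\tanh$ network of bounded width in which the rows of $B$ have norm $\Theta(1)$ and $n\le\binom{p+\ell-1}{\ell}$. After an inverse polynomial random perturbation of $B$ and $C$, it can be learned in polynomial time from a scalar output. The recurrent matrix $A$ is not perturbed (Corollary~\ref{cor:smoothed}).

\item \textbf{Recording one neuron.} Suppose that $C=e_1^\top$ and that the controllability condition holds. If all other neurons connect to the first with inverse polynomial weights, then $s=2$ and we learn the whole network in polynomial time. If the state is bounded, we get quasi-polynomial time even for $s=\poly\log n$, which covers sparse networks of logarithmic diameter.

\item \textbf{Hidden spins.} In a kinetic Ising model, the activities are replaced by random signs with conditional means $\tanh(x_t+Bu_t)$. This is a hidden Markov model with $2^n$ states, and it is a special case of \eqref{eq:rnn}. Under our observability and controllability conditions, we learn it at any constant width from a linear readout in $\poly(n)$ time.
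\end{itemize}

None of the three parameters that we held fixed can enter the bound polynomially.

\begin{theorem}[Sample Complexity Lower Bounds, informal Theorem~\ref{thm:lower}]
Learning a $\tanh$ network can require a trajectory of length $e^{\Omega(s)}$, or $e^{\Omega(\Lambda)}$, or $\exp(\ell^{\Omega(1)})$, in each case with the other two parameters constant.
\end{theorem}

\begin{remark}
The upper and lower bounds do not match quantitatively, and the degree of our polynomial is large. The method relies on the nonlinearity and on Gaussian inputs, so it does not subsume the linear result of \cite{BLMY23}. We do not prove that dense random networks in the chaotic regime are unsaturated, although the theorem applies to any trajectory that is.
\end{remark}

\section{Related Work}

\paragraph{Feedforward networks and tensors.}
Decomposing Hermite moment tensors is a standard way to find the first layer of a network \cite{JSA15,SA16}. Awasthi, Tang and Vijayaraghavan \cite{ATV21} handle overcomplete one-hidden-layer ReLU networks with biases under a condition on $Q_\ell$ like ours, and use tensors of several orders because a bias can make one Hermite coefficient vanish. Our first step follows this approach, with a variant of Jennrich's algorithm \cite{LRA93}. The smoothed analysis of tensor powers goes back to \cite{BCMV14,ABG14}. If some neurons receive no direct input, then \eqref{eq:rnn} contains ReLU networks with two hidden layers, which are cryptographically hard to learn under Gaussian inputs \cite{CGKM22}.

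\paragraph{Recovering a latent index.}
The identity in Section~\ref{sec:thought} is Lewbel's special regressor method from econometrics \cite{Lew00}. Separating ridge functions by differential operators is also classical \cite{BP99}, as is inverting a logistic convolution by imaginary shifts \cite{HW55}. Our contribution is to learn such measurements for individual neurons from their unlabeled sum, and to compose them through time.

\paragraph{Networks with hidden units.}
Inference in kinetic Ising models with hidden spins has been studied with likelihood and mean-field methods \cite{DR13,TH14}. These do not come with polynomial time recovery guarantees.

\section{Technical Overview}

\subsection{A Thought Experiment}\label{sec:thought}

Suppose we observe one threshold neuron, $y_t=\operatorname{sign}(x_t+u_t)$, and that $|x_t|\le L$. Let $\varphi$ be the Gaussian density and put $\Xi(u)=\one[|u|\le L]/(2\varphi(u))$. Since $u_t$ is independent of the past,
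\[
\E[\,\Xi(u_t)y_t\mid\text{past}\,]=\frac12\int_{-L}^{L}\operatorname{sign}(x_t+u)\,du=x_t .
\]
So $\Xi(u_t)y_t$ is an unbiased measurement of the hidden state, however that state was produced. Its variance is $e^{O(L^2)}$, which is polynomial for $L=O(\sqrt{\log(n/\epsilon)})$. Its errors are martingale differences, so they average out without any mixing.

Now $x_{t+1,i}$ is itself a noisy linear combination of the activities $a_t$, with the $i$-th row of $A$ as its coefficients. A measurement of it therefore acts as a \emph{new output} of the network. If we could carry out the thought experiment on every neuron that contributes to an output, then we could explore the whole network by breadth-first search.

\subsection{Learning to Measure the State}

\paragraph{Finding the directions.}
We first need the vectors $b_j$. Correlating an output $\sum_jc_ja_{t,j}$ with the Hermite tensor $H_k(u_t)$ gives $\sum_j\lambda_{j,k}b_j^{\otimes k}$. The coefficients are time averages that depend on the hidden states, and they can cancel. We use monotonicity of the activation to show that they cannot cancel at all orders between $2\ell+1$ and $O(\ell^2)$. There need not be a gap between the large and small coefficients, so we give a decomposition algorithm that certifies an error bound for each component separately.

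\paragraph{Isolating a neuron.}
A differential operator of order $\ell$ in the input annihilates every neuron except the $j$-th. Importance weighting lets us evaluate the result as if the mean of the input were $vb_j$. Integrating over $v$ then recovers the response curve of the neuron, and one more integration recovers its state.

\paragraph{Exponential tails.}
For $\tanh$, truncating the integral at $L$ causes error $e^{-\Theta(L)}$ while the variance is $e^{\Theta(L^2)}$. This would only give a quasi-polynomial algorithm. We let $v$ be complex. Averaging over a segment of imaginary shifts turns a Gaussian-smoothed $\tanh$ exactly into an error function, which has Gaussian tails. The length of the segment depends on the unknown norm of the $j$-th row of $B$. We find that norm from the imaginary period of $\tanh$.

\paragraph{Controlling the errors.}
The bias of one round is amplified by later rounds. Our importance weights have much smaller $L^1$ norms than $L^2$ norms, so we keep two error terms, one for each norm. For bounded states, this keeps the exponent of the running time polynomial in $s$.

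\section{Formal Setup}\label{sec:setup}

\begin{model}[Recurrent Network]\label{model}
Let $A\in\R^{n\times n}$, $B\in\R^{n\times p}$, $C\in\R^{m\times n}$, and let \eqref{eq:rnn} hold with $\sigma=(\sigma_1,\dots,\sigma_n)$. There is a filtration $(\cF_t)$ such that $x_t$ is $\cF_t$-measurable, $u_t,w_t,z_t$ are $\cF_{t+1}$-measurable, and $u_t\sim N(0,I_p)$ is independent of $\cF_t$. The learner sees $(u_t,y_t)$ for $0\le t<T$.
\end{model}

Write the $j$-th row of $B$ as $\beta_jb_j^\top$ with $\beta_j>0$ and $\norm{b_j}=1$. The \emph{normalized state} is $\theta_{t,j}=x_{t,j}/\beta_j$, so that $a_{t,j}=\sigma_j(\beta_j(\theta_{t,j}+\ip{b_j,u_t}))$. Throughout, $\Lambda,\kappa,R\ge1$ and $\gamma\le1$.

\subsection{Assumptions on the network}

\begin{definition}[Types of Neurons]
The network has one of three types, and the learner knows which.
\begin{enumerate}
\item \textbf{Tanh.} $\sigma_j=\tanh$ and $1/\Lambda\le\beta_j\le\Lambda$.
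\item \textbf{Unknown sigmoid.} $\sigma_j(v)=2\Pr[\xi_j\le v]-1$, where $\xi_j$ has an unknown law with $\E\xi_j=0$ and $\E e^{\xi_j^2/\Lambda^2}\le2$, and $\beta_j=1$.
\item \textbf{ReLU.} $\sigma_j(v)=\max(v,0)$ and $\beta_j=1$.
\end{enumerate}
We call the first two types \emph{sigmoidal}.
\end{definition}

In the last two types, $\beta_j=1$ just fixes a scaling symmetry. The second type includes the sign, hard $\tanh$ and error functions, and different neurons may have different activations.

\begin{definition}[Well-Behaved Network]\label{def:well}
A network is \emph{well-behaved} if the following hold, with $\ell\ge2$ and $s\le n$.
\begin{enumerate}
\item \textbf{Bounded weights.} The entries of $A$ and $C$ have magnitude at most $R$.
\item \textbf{Controllability.} $\norm{Q_\ell f}\ge\norm{f}/\kappa$ for all $f\in\R^n$.
\item \textbf{Observability.} $V_s=[n]$, where $V_1=\{j:\max_i|C_{ij}|\ge\gamma\}$ and
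\[
V_{d+1}=V_1\cup\{j:|A_{ij}|\ge\gamma\text{ for some }i\in V_d\}.
\]
\item \textbf{Orientation (ReLU only).} If $M_j$ is the $j$-th column of $\left[\begin{smallmatrix}C\\A\end{smallmatrix}\right]$, then $\norm{\sum_jf_jM_jb_j^\top}_F\ge\norm f/\kappa$ for all $f\in\R^n$.
\end{enumerate}
\end{definition}

The last condition is used only to tell $\max(v,0)$ from $\max(-v,0)$, which differ by a linear function. By the Schur product theorem, it holds if the least singular value of $A$ is at least $1/\kappa$.

\subsection{Assumptions on the disturbances and the trajectory}

\begin{definition}[Admissible Disturbances]\label{def:noise}
The disturbances $e_t=(w_t,z_t)$ are \emph{admissible} if
\[
\E[e_t\mid\cF_t,u_t]=\mu_t+D_tu_t,\qquad
\E[\norm{e_t}^2\mid\cF_t,u_t]\le R^2(1+\norm{x_t}^2+\norm{u_t}^2),
\]
where $\mu_t$ and $D_t$ are $\cF_t$-measurable. For ReLU networks we require $D_t=0$. The network has \emph{bias $h$} if $\E[w_t\mid\cF_t,u_t]=h$ for all $t$.
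\end{definition}

This allows unknown linear terms in $x_t$ and, for sigmoidal networks, in $u_t$, such as leaks and feedthrough. It also allows stochastic neurons. If a bounded vector $\tilde a_t$ with conditional mean $a_t$ replaces $a_t$, then we put $A(\tilde a_t-a_t)$ into $w_t$ and $C(\tilde a_t-a_t)$ into $z_t$.

\begin{definition}[Non-Saturation]
A trajectory is \emph{$\Lambda$-unsaturated} if $\frac1T\sum_{t<T}\exp(\theta_{t,j}^2/\Lambda^2)\le2$ for every $j$. It is \emph{$\Lambda$-bounded} if $|\theta_{t,j}|\le\Lambda$ for every $j$ and every $t<T$.
\end{definition}

\section{Preliminaries}

We write $\avg$ for an average, and $a=b\pm c$ to mean $|a-b|\le c$. The pairing $\ip{\cdot,\cdot}$ is bilinear, also on complex tensors. The variable $Z$ is standard normal, with density $\varphi$ and distribution function $\Phi$. For a function of the inputs, $\norm\cdot_q$ is its $L^q$ norm under the Gaussian measure. Given an accuracy $\epsilon\le1$ and a failure probability $\delta\le1$, set
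\[
N=(2p)^{\ell^3}\cdot\frac{nm\kappa R}{\gamma\epsilon\delta}.
\]

Let $T_0=\lfloor T/(10s)\rfloor$. A \emph{window} is a set of $T_0$ consecutive times in $\{0,\dots,T-1\}$. We treat two cases together. In the \emph{unsaturated case}, $\cE$ is the event that the trajectory is $\Lambda$-unsaturated. In the \emph{bounded case}, $\cE$ is the event that it is $\Lambda$-bounded. Having defined $\cE$, we multiply $\Lambda$ by $\sqrt{\log_2(40s)}$ in the first case and by $2$ in the second. By Jensen's inequality, on $\cE$ every window $I$ and every neuron $j$ now satisfy
\begin{equation}\label{eq:window}
\avg_{t\in I}\exp(\theta_{t,j}^2/\Lambda^2)\le2 .
\end{equation}
Until the end of Section~\ref{sec:params}, \emph{the constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on this enlarged $\Lambda$.} From \eqref{eq:window}, for every $L>0$,
\begin{equation}\label{eq:tail}
\avg_{t\in I}\,(1+\theta_{t,j}^2)\,\one[|\theta_{t,j}|>L/2]\le O(1)\,e^{-\Omega(L^2)}.
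\end{equation}

\subsection{Gaussian Background}

For $F:\R\to\R$ of at most exponential growth, let $\tilde F(v)=\int F(z)\varphi(z-v)\,dz$. This is an entire function of $v$.

\begin{fact}[Derivative Bounds]\label{fact:smooth}
For real $a,\tau$ and $k\ge0$,
\[
|\tilde F^{(k)}(a+\ii\tau)|\le k!\,e^{(|\tau|+1)^2/2}\max_{|a'-a|\le1}\E|F(a'+Z)| .
\]
If $|F|\le1$, then also $|\tilde F^{(k)}(a)|\le\sqrt{k!}$.
\end{fact}
\begin{proof}
For the first bound, use $|\varphi(z-a-\ii\tau)|=e^{\tau^2/2}\varphi(z-a)$ and Cauchy's estimate on a circle of radius one. For the second, $\tilde F^{(k)}(a)$ is the correlation of $F(a+Z)$ with the $k$-th Hermite polynomial, whose norm is $\sqrt{k!}$.
\end{proof}

Let $S_j$ be the smoothing of $z\mapsto\sigma_j(\beta_jz)$, so that $\E[a_{t,j}\mid\cF_t]=S_j(\theta_{t,j})$. For ReLU, $S_j'=\Phi$ is the smoothing of a step. Hence for all three types,
\begin{equation}\label{eq:Sbound}
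|S_j^{(k)}(v)|\le O(k!)\qquad\text{when }k\ge1\text{ and }|\operatorname{Im}v|=O(1).
\end{equation}

The Hermite tensor is $H_k(u)=(-1)^k\nabla^k\varphi_p(u)/\varphi_p(u)$, where $\varphi_p$ is the density of $N(0,I_p)$. It equals $\E_g(u+\ii g)^{\otimes k}$ for $g\sim N(0,I_p)$. So for $\nu\in\mathbb C^p$, Gaussian moment bounds give
\begin{equation}\label{eq:Hbound}
\big(\E\norm{H_k(u-\nu)}_F^8\big)^{1/8}\le\big(O(p+k)+\norm\nu\big)^k .
\end{equation}

\begin{fact}[Shifted Stein Identity]\label{fact:stein}
For a unit vector $b\in\R^p$, a real $\theta$ and $\nu\in\mathbb C^p$,
\[
\E\Big[e^{\ip{\nu,u}-\ip{\nu,\nu}/2}H_k(u-\nu)\,F(\theta+\ip{b,u})\Big]=\tilde F^{(k)}(\theta+\ip{b,\nu})\,b^{\otimes k}.
\]
In particular, for $k\ge2$ the entries of $e^{\ip{\nu,u}}H_k(u-\nu)$ are orthogonal to all affine functions of $u$.
\end{fact}
\begin{proof}
The identity $\int\varphi_p(u-\nu)F(\theta+\ip{b,u})\,du=\tilde F(\theta+\ip{b,\nu})$ holds for real $\nu$, and hence for complex $\nu$. Differentiate it $k$ times in $\nu$. For the last claim, take $F$ affine.
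\end{proof}

\begin{fact}[Imaginary Shifts]\label{fact:imag}
Let $S$ be the smoothing of $\tanh(\beta z)$, and let $\tau$ be uniform on $[-\frac{\pi}{2\beta},\frac{\pi}{2\beta}]$. For all $v\in\mathbb C$,
\[
\E_\tau S'(v+\ii\tau)=2\varphi(v),\qquad
S\Big(v+\frac{\ii\pi}{\beta}\Big)-S(v)=\frac{2\pi\ii}{\beta}\,\varphi\Big(v+\frac{\ii\pi}{2\beta}\Big).
\]
\end{fact}
\begin{proof}
We have $\tanh v=2\Pr[\xi\le v]-1$, where $\xi$ has density $\frac12\operatorname{sech}^2$ and characteristic function $\chi(\zeta)=(\pi\zeta/2)/\sinh(\pi\zeta/2)$. So $S'/2$ is the density of $Z+\xi/\beta$, and
\[
S'(v)=\frac1\pi\int e^{-\ii\zeta v}e^{-\zeta^2/2}\chi(\zeta/\beta)\,d\zeta\qquad(v\in\mathbb C).
\]
Averaging over $v+\ii\tau$ multiplies the integrand by $\E e^{\zeta\tau}=1/\chi(\zeta/\beta)$. This proves the first identity. The second is the first, applied at $v+\ii\pi/(2\beta)$.
\end{proof}

\subsection{Signals, Probes and Surrogates}

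A \emph{signal} is a sequence of the form $Y_t=y_{t,i}$ or $Y_t=\omega\theta_{t+1,i}$, with $i$ and $\omega\in\{\pm1\}$ fixed. It equals $\ip{c,a_t}$ plus a multiple of a coordinate of $e_t$. We call $c$ the \emph{row} of the signal. It is the $i$-th row of $C$ or $\omega/\beta_i$ times the $i$-th row of $A$, so $\norm c_\infty\le\Lambda R$.

\begin{definition}[Probe and Response]
A \emph{probe} is a function $\Psi:\R^p\to\mathbb C$ with $\norm\Psi_4<\infty$ that is orthogonal to all affine functions. For ReLU networks, orthogonality to constants suffices. Its \emph{response} on a row $c$ is
\[
\cR_c\Psi(\theta)=\E_u\Big[\Psi(u)\sum_jc_j\,\sigma_j\big(\beta_j(\theta_j+\ip{b_j,u})\big)\Big].
\]
\end{definition}

The conditional mean of an admissible disturbance is orthogonal to every probe. Therefore
\begin{equation}\label{eq:response}
\E[\Psi(u_t)Y_t\mid\cF_t]=\cR_c\Psi(\theta_t).
\end{equation}
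The next definition says when an observable sequence can replace a hidden signal.

\begin{definition}[Surrogate]\label{def:surrogate}
A \emph{surrogate of length $d$} is a sequence
\[
\hat Y_t=\Psi_1(u_{t+1})\cdots\Psi_d(u_{t+d})\,y_{t+d,i}
\]
given by fixed probes. It has \emph{error $(\alpha,\alpha')$} for the signal $Y$ if
\[
\E\Big[\one_\cE\,\Big|\avg_{t\in I}W_t(\hat Y_t-Y_t)\Big|\ \Big|\ \cF_{t_0}\Big]\le\alpha\norm W_1+\alpha'\norm W_2
\]
whenever $W_t=W(u_{t-r},\dots,u_t)$ for a fixed function $W$ and some $r\ge0$, the window $I$ has $\max I+d<T$, and $0\le t_0\le\min I-r$.
\end{definition}

An output coordinate is a surrogate for itself, with length $0$ and error $(0,0)$.

\section{Algorithm}

We divide the trajectory into $5s$ \emph{epochs} of $2T_0$ steps. To \emph{measure} a probe $\Psi$ on a signal with surrogate $\hat Y$ is to compute $\avg_{t\in I}\Psi(u_t)\hat Y_t$, where $I$ is the first half of the current epoch. Our surrogates have length at most $s\le T_0$, so this uses only data from that epoch. The probes and surrogates used in an epoch are built from earlier epochs. They are therefore fixed once we condition on $\cF_{\min I}$ and on the coins of the algorithm.

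The algorithm runs in $s$ stages. The numbers $K=O(\ell^2)$ and $\lambda_0=e^{-O(\ell)}$ below come from Lemma~\ref{lem:nonvanishing}, and the parameters $L_d,\alpha_d$ are chosen in Section~\ref{sec:params}.

\begin{mdframed}
\begin{algorithm}[Learning a Recurrent Network]\label{alg:main}\mbox{}
\begin{description}
\item[Input:] The trajectory, the type of the neurons, and $n,\Lambda,R,\kappa,\ell,\gamma,s,\epsilon,\delta$.
\item[Operation:]\mbox{}
\begin{enumerate}
\item Let the current signals be the $m$ outputs.
\item For $d=1,\dots,s$, run Algorithm~\ref{alg:stage} with parameters $L_d,\alpha_d$. The new current signals are the outputs and the states of the neurons that it tracks.
\item On two fresh epochs, read off the weights and the bias as in Section~\ref{sec:params}.
\end{enumerate}
\item[Output:] $\hat A,\hat B,\hat C,\hat h$.
\end{description}
\end{algorithm}
\end{mdframed}

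\begin{mdframed}
\begin{algorithm}[Tracking New Neurons]\label{alg:stage}\mbox{}
\begin{description}
\item[Input:] Surrogates for the current signals, parameters $L,\alpha$, and three fresh epochs.
\item[Operation:]\mbox{}
\begin{enumerate}
\item \textbf{Directions.} On the first epoch, for each current signal and each $2\ell<k\le K$, measure the entries of $H_k$ to get a tensor $\hat\cT_k$. Decompose these tensors and merge the results into unit vectors $\hat b_j$, $j\in J$ (Section~\ref{sec:directions}). Let $P_j$ be the tensor of least norm with $\ip{P_j,\hat b_i^{\otimes\ell}}=\one[i=j]$ for $i\in J$. Define
\begin{equation}\label{eq:Psi}
\Psi_{j,v}(u)=e^{v\ip{\hat b_j,u}-v^2/2}\,\big\langle P_j,H_\ell(u-v\hat b_j)\big\rangle\qquad(v\in\mathbb C).
\end{equation}
\item \textbf{Parents.} \emph{Track} $j$ if $|\ip{\hat\cT_k,P_j\otimes\hat b_j^{\otimes(k-\ell)}}|\ge\gamma\lambda_0/(2\Lambda)$ for some signal and some $k$. Choose one such signal as the \emph{parent} of $j$.
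\item \textbf{Slopes.} For $\tanh$, use the second epoch to compute $\hat\beta_j$ for each tracked $j$ (Lemma~\ref{lem:slope}). Otherwise set $\hat\beta_j=1$.
\item \textbf{Surrogates.} For each tracked $j$, form the probes $\Pi_{j,v}$ and $\Xi_j$ in \eqref{eq:Pi}. On the third epoch, measure $\Pi_{j,L}$ on the parent of $j$, and call the result $\hat c_j$.
\end{enumerate}
\item[Output:] For each tracked $j$, the estimates $\hat b_j,\hat\beta_j$ and the surrogate $\Xi_j(u_{t+1})\hat Y_{t+1}/\hat c_j$, where $\hat Y$ is the surrogate of its parent.
\end{description}
\end{algorithm}
\end{mdframed}

\begin{theorem}[Learning a Recurrent Network]\label{thm:main}
Consider a well-behaved network with admissible disturbances. Say that Algorithm~\ref{alg:main} \emph{succeeds} if there is a signed permutation matrix $U$, which is a permutation matrix in the ReLU case, such that
\[
\max\big(\norm{\hat A-UAU^\top},\ \norm{\hat B-UB},\ \norm{\hat C-CU^\top}\big)\le\epsilon,
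\]
and also $\norm{\hat h-Uh}\le\epsilon$ if the network has bias $h$. There are constants $c(\Lambda,s)$ and $c(\Lambda)$ such that, with the corresponding choice of parameters in Section~\ref{sec:params}:
\begin{enumerate}
\item[(a)] If $T\ge N^{c(\Lambda,s)}$, the probability that the trajectory is $\Lambda$-unsaturated and the algorithm fails is at most $\delta$.
\item[(b)] If $T\ge(2^sN)^{c(\Lambda)s^2}$, the probability that the trajectory is $\Lambda$-bounded and the algorithm fails is at most $\delta$.
\end{enumerate}
The algorithm uses $\poly(T)$ arithmetic operations.
\end{theorem}

The main work is the analysis of one stage. Its parameters will satisfy
\begin{equation}\label{eq:regime}
e^{-L^2/C_0}\le\alpha\le(Ne^L)^{-C_0},\qquad T^{-1/3}\le\alpha'\le e^{-C_0L^2},
\end{equation}
where $L>0$ and $C_0$ is a sufficiently large constant depending only on $\Lambda$.

\begin{theorem}[Tracking New Neurons]\label{thm:stage}
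Assume \eqref{eq:regime}, and suppose that each current signal has a surrogate of length less than $d\le s$ and error $(\alpha,\alpha')$. Put
\[
\alpha_+=(Ne^L)^{C_0}\alpha,\qquad \alpha'_+=e^{C_0L^2}\alpha'+e^{-L^2/C_0},
\]
where the last term is omitted in the bounded case. Conditioned on the earlier epochs, with probability at least $1-\delta/(2s)$, either $\cE$ fails or both of the following hold.
\begin{enumerate}
\item Algorithm~\ref{alg:stage} tracks every neuron $j$ with $|c_j|\ge\gamma/\Lambda$ for the row $c$ of some current signal.
\item For each tracked $j$ there is a sign $\omega_j$ such that $\norm{\hat b_j-\omega_jb_j}\le\alpha_+$ and $|\hat\beta_j-\beta_j|\le\alpha_+$, and the new surrogate has length at most $d$ and error $(\alpha_+,\alpha'_+)$ for the signal $\omega_j\theta_{t+1,j}$.
\end{enumerate}
\end{theorem}

\section{Analysis of Algorithm~\ref{alg:stage}}

We assume the hypotheses of Theorem~\ref{thm:stage} throughout this section. The symbol $\Gamma$ denotes a quantity of the form $(Ne^L)^{O(1)}$, which may change from line to line. No implied constant depends on $C_0$, which is chosen last. Note that $(p+K)^K=N^{O(1)}$ and $L^\ell\le\ell!\,e^L\le\Gamma$. Condition \eqref{eq:regime} gives $\log N+L\le L^2/C_0^2$, and so
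\begin{equation}\label{eq:rules}
L\ge C_0\ell^{3/2}/2,\qquad \Gamma e^{-\Omega(L^2)}\le e^{-L^2/C_0}\le\alpha,\qquad \Gamma e^{O(L^2)}\alpha'\le\alpha,\qquad \Gamma\alpha\le1/\Gamma .
\end{equation}

A statement holds \emph{whp} if, conditioned on the earlier epochs, the probability that $\cE$ occurs and the statement fails is at most $N^{-c}$. The constant $c$ can be made as large as we like by enlarging $\Gamma$. We make $N^{O(1)}$ such statements, so a union bound gives the failure probability $\delta/(2s)$.

\subsection{Measurements Concentrate}

\begin{lemma}[One Step]\label{lem:step}
Let $\Psi$ be a probe, $Y$ a signal with row $c$, $I$ a window, and $t_0\le\min I$. Let $X_t$ be $\cF_t$-measurable with $\E[|X_t|^2\mid\cF_{t_0}]\le1$ for $t\in I$. Then
\[
\E\Big[\one_\cE\Big|\avg_{t\in I}X_t\big(\Psi(u_t)Y_t-\cR_c\Psi(\theta_t)\big)\Big|\ \Big|\ \cF_{t_0}\Big]\le N^{O(1)}T^{-1/3}\norm\Psi_4 .
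\]
\end{lemma}
\begin{proof}
On $\cE$ we have $\norm{\theta_t}_\infty\le\Lambda\sqrt{\log(2T)}$ for all $t\in I$. Multiply the $t$-th summand by the indicator of this $\cF_t$-measurable bound, and then drop $\one_\cE$. By \eqref{eq:response}, the summands are martingale differences. Definition~\ref{def:noise} gives $\E[Y_t^2\mid\cF_t,u_t]\le N^{O(1)}(1+\norm{x_t}^2+\norm{u_t}^2)$. By Cauchy--Schwarz, each summand has second moment at most $N^{O(1)}\norm\Psi_4^2\log T$. They are orthogonal and there are $T_0\ge T/(20n)$ of them, which proves the bound.
\end{proof}

Call a probe \emph{tame} if $\norm\Psi_1\le\Gamma$ and $\norm\Psi_4\le e^{O(L^2)}$.

\begin{corollary}[Accuracy of a Measurement]\label{cor:measure}
For a tame probe $\Psi$ and a current signal with row $c$ and surrogate $\hat Y$,
\[
\E\Big[\one_\cE\Big|\avg_{t\in I}\Psi(u_t)\hat Y_t-\avg_{t\in I}\cR_c\Psi(\theta_t)\Big|\ \Big|\ \cF_{\min I}\Big]\le\Gamma\alpha .
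\]
In particular, whp the measurement equals $\avg_{t\in I}\cR_c\Psi(\theta_t)\pm\Gamma\alpha$.
\end{corollary}
\begin{proof}
Apply Definition~\ref{def:surrogate} with $W_t=\Psi(u_t)$, then Lemma~\ref{lem:step} with $X_t=1$, and then \eqref{eq:rules}. The last statement is Markov's inequality.
\end{proof}

\subsection{Finding the Directions}\label{sec:directions}

By \eqref{eq:Hbound}, the entries of $H_k$ are tame probes for $2\le k\le K$. By Fact~\ref{fact:stein} and Corollary~\ref{cor:measure}, whp the tensors measured on a signal with row $c$ satisfy
\begin{equation}\label{eq:tensor}
\Big\|\hat\cT_k-\sum_j\lambda_{j,k}\,b_j^{\otimes k}\Big\|_F\le\Gamma\alpha,\qquad\text{where }\lambda_{j,k}=c_j\avg_{t\in I}S_j^{(k)}(\theta_{t,j}).
\end{equation}
By \eqref{eq:Sbound}, $|\lambda_{j,k}|\le N^{O(1)}|c_j|$. We show that the reverse inequality holds for some $k$.

\begin{lemma}[The Coefficients Cannot All Cancel]\label{lem:nonvanishing}
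There are $K=O(\ell^2)$ and $\lambda_0=e^{-O(\ell)}$ with the following property. If \eqref{eq:window} holds, then $|\avg_{t\in I}S_j^{(k)}(\theta_{t,j})|\ge\lambda_0$ for some $2\ell<k\le K$.
\end{lemma}
\begin{proof}
Let $F(v)=\avg_t(1+S_j(\theta_{t,j}+v))/2$ for a sigmoidal neuron, and $F(v)=\avg_tS_j'(\theta_{t,j}+v)$ for ReLU. This is the distribution function of $X=\xi_j/\beta_j+Z-\theta_{t,j}$, where $t$ is uniform in $I$. Here $\xi_j$ is as in Fact~\ref{fact:imag} for $\tanh$, and $\xi_j=0$ for ReLU. Since $\E|X|=O(1)$, there is an $r=O(1)$ with $r\ge1$ and $\Pr[|X|\ge r]\le1/4$.

Let $q=2\ell+1$ and $v_i=(2i-q)r$ for $0\le i\le q$. Let $i_0$ be the number of indices with $v_i<X$. Then
\[
\sum_{i=0}^q(-1)^i\binom qiF(v_i)=\E\sum_{i\ge i_0}(-1)^i\binom qi=\E\Big[(-1)^{i_0}\binom{2\ell}{i_0-1}\Big].
\]
With probability at least $3/4$ we have $i_0=\ell+1$, which gives the largest binomial coefficient. So the sum has magnitude at least $\frac12\binom{2\ell}\ell\ge1$.

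Now expand $F$ in its Taylor series at $0$. The finite difference annihilates the terms of degree less than $q$, so
\[
1\le2^q\sum_{k\ge q}|F^{(k)}(0)|\frac{(qr)^k}{k!}.
\]
Fact~\ref{fact:smooth} gives $|F^{(k)}(0)|\le\sqrt{k!}$. For $k>K_0=\lceil12q^2r^2\rceil$ we have $(qr)^k/\sqrt{k!}\le(eq^2r^2/k)^{k/2}\le2^{-k}$. These terms contribute at most $2^{q-K_0}\le1/2$. Hence $|F^{(k)}(0)|\ge2^{-q-1}e^{-qr}$ for some $q\le k\le K_0$. Take this number as $\lambda_0$, and take $K=K_0+1$.
\end{proof}

Since $\norm{b^{\otimes\ell}-b'^{\otimes\ell}}\le\ell\norm{b-b'}$ for unit vectors, controllability implies
\begin{equation}\label{eq:sep}
\min(\norm{b_i-b_j},\norm{b_i+b_j})\ge\sqrt2/(\ell\kappa)\qquad(i\ne j).
\end{equation}

\begin{lemma}[Decomposition without a Gap]\label{lem:decomp}
Let $2\ell<k\le K$ and $|\lambda_j|\le N^{O(1)}$. Suppose we are given $\eta\le1$ and $\hat\cT$ with $\norm{\hat\cT-\sum_j\lambda_jb_j^{\otimes k}}_F\le\eta$. There are $\Delta=N^{O(1)}$ and a randomized $\poly(N/\eta)$ time algorithm that outputs a list of pairs $(\hat b,\rho)$, with $\norm{\hat b}=1$, such that whp:
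\begin{enumerate}
\item In each pair, $\hat b$ is within $\rho$ of some $\pm b_j$.
\item If $|\lambda_j|\ge\Delta\eta$, then in some pair $\hat b$ is within $\rho$ of $\pm b_j$ and $\rho\le\Delta\eta/|\lambda_j|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw $g,g'\in\R^p$ and a tensor $G$ of order $k-2\ell-1$, all with independent standard Gaussian entries. Contract the exact tensor with $G\otimes g$ and with $G\otimes g'$. This gives the $p^\ell\times p^\ell$ matrices
\[
M=Q_\ell\diag(\mu_j)Q_\ell^\top,\qquad M'=Q_\ell\diag(\mu_jr_j)Q_\ell^\top,
\]
where $\mu_j=\lambda_j\ip{G,b_j^{\otimes(k-2\ell-1)}}\ip{g,b_j}$ and $r_j=\ip{g',b_j}/\ip{g,b_j}$. Let $\hat M,\hat M'$ be the same contractions of $\hat\cT$. Given $g$, the difference $r_i-r_j$ is Gaussian, and by \eqref{eq:sep} its standard deviation is at least $1/(\ell\kappa|\ip{g,b_i}|)$. So for some $D=N^{O(1)}$, whp
\[
\frac{|\lambda_j|}D\le|\mu_j|\le D,\quad |r_j|\le D,\quad |r_i-r_j|\ge\frac2D\ \ (i\ne j),\quad \norm{\hat M-M},\norm{\hat M'-M'}\le D\eta .
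\]
We may assume $\eta<1/D$, since otherwise the empty list works for a large enough $\Delta$.

For each $r$ in a grid of spacing $\eta$ in $[-D,D]$, solve the generalized eigenvalue problem
\[
\varrho(r)^2=\min\big\{\norm{(\hat M'-r\hat M)f}^2+\eta^2\norm f^2:\ \norm{\hat Mf}=1\big\}.
\]
(If $\hat M=0$, output nothing.) Reshape $\hat Mf$ into a $p\times p^{\ell-1}$ matrix, and let $\hat b$ be its top left singular vector.

To bound the error of $\hat b$, write $Mf=\sum_i\nu_ib_i^{\otimes\ell}$. Then $(M'-rM)f=\sum_i\nu_i(r_i-r)b_i^{\otimes\ell}$. Since $\eta\norm f\le\varrho(r)$, this vector has norm at most $3D^2\varrho(r)$. Let $r_j$ be the ratio closest to $r$. For $i\ne j$ we have $|r_i-r|\ge1/D$, so controllability gives $|\nu_i|\le3\kappa D^3\varrho(r)$. Thus the unit vector $\hat Mf$ is within $4n\kappa D^3\varrho(r)$ of $\nu_jb_j^{\otimes\ell}$. By the perturbation bound for the singular vector of a rank one matrix, $\hat b$ is within $\rho=O(n\kappa D^3)\varrho(r)$ of $\pm b_j$. We output $(\hat b,\rho)$. This proves the first claim.

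For the second claim, take a grid point $r$ within $\eta$ of $r_j$, so that $r_j$ is the ratio closest to $r$. Take $f$ with $Q_\ell^\top f$ equal to the $j$-th basis vector and $\norm f\le\kappa$. Then $\norm{\hat Mf}\ge|\mu_j|-D\kappa\eta\ge|\lambda_j|/(2D)$ if $\Delta\ge2D^2\kappa$. Both $\norm{(\hat M'-r\hat M)f}$ and $\eta\norm f$ are at most $3D^2\kappa\eta$. Rescaling $f$ gives $\varrho(r)\le N^{O(1)}\eta/|\lambda_j|$, as required.
\end{proof}

We apply the lemma to every tensor in \eqref{eq:tensor}, with $\eta=\Gamma\alpha$, and merge the lists as follows. Discard the pairs with $\rho>1/(10n\ell\kappa)$. By \eqref{eq:sep}, two remaining vectors belong to the same neuron exactly when their distance up to sign is at most $1/(5\ell\kappa)$. Let $J$ be the set of neurons that appear. For each $j\in J$ keep the pair $(\hat b_j,\rho_j)$ with the smallest radius, and let $\omega_j$ be the sign with $\norm{\hat b_j-\omega_jb_j}\le\rho_j$. Then for the row $c$ of every current signal,
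\begin{equation}\label{eq:dirs}
\rho_j\le\frac1{10n\ell\kappa}\ \text{ and }\ |c_j|\rho_j\le\Gamma\alpha\quad(j\in J),\qquad\quad |c_j|\le\Gamma\alpha\quad(j\notin J).
\end{equation}
Indeed, Lemma~\ref{lem:nonvanishing} gives a $k$ with $|\lambda_{j,k}|\ge\lambda_0|c_j|$. If $|\lambda_{j,k}|\ge10n\ell\kappa\Delta\eta$, then $j\in J$ and $\rho_j\le\Delta\eta/|\lambda_{j,k}|$. Otherwise $|c_j|\le\Gamma\alpha$.

\subsection{Isolating a Neuron}

\begin{lemma}[Isolation]\label{lem:isolate}
Assume \eqref{eq:dirs}. Let $j\in J$, $|\operatorname{Re}v|\le2L$ and $|\operatorname{Im}v|\le10\Lambda$. Then $\Psi_{j,v}$ is a tame probe. If $\omega_j=1$, then for the row $c$ of every current signal and every $\theta\in\R^n$,
\[
\cR_c\Psi_{j,v}(\theta)=c_jS_j^{(\ell)}(\theta_j+v)\pm\Gamma\alpha .
\]
\end{lemma}
\begin{proof}
By the first bound in \eqref{eq:dirs}, the matrix with columns $\hat b_i^{\otimes\ell}$, $i\in J$, has least singular value at least $1/(2\kappa)$. So $P_j$ exists and $\norm{P_j}_F\le2\kappa$. The other two bounds give
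\begin{equation}\label{eq:leak}
\sum_{i=1}^n|c_i|\,\big|\ip{P_j,b_i^{\otimes\ell}}-\omega_j^\ell\one[i=j]\big|\le\Gamma\alpha .
\end{equation}
By Fact~\ref{fact:stein}, $\Psi_{j,v}$ is a probe and
\[
\cR_c\Psi_{j,v}(\theta)=\sum_ic_i\ip{P_j,b_i^{\otimes\ell}}\,S_i^{(\ell)}\big(\theta_i+v\ip{\hat b_j,b_i}\big).
\]
By \eqref{eq:leak}, \eqref{eq:Sbound} and $|c_j|\,|\ip{\hat b_j,b_j}-\omega_j|\le\Gamma\alpha$, this equals
\begin{equation}\label{eq:oriented}
c_j\,\omega_j^\ell\,S_j^{(\ell)}(\theta_j+\omega_jv)\pm\Gamma\alpha .
\end{equation}
For tameness, write $v=a+\ii\tau$. The exponential in \eqref{eq:Psi} has modulus $e^{\tau^2/2}\varphi_p(u-a\hat b_j)/\varphi_p(u)$. Changing variables and using \eqref{eq:Hbound},
\[
\norm{\Psi_{j,v}}_1=e^{\tau^2/2}\,\E\big|\ip{P_j,H_\ell(u-\ii\tau\hat b_j)}\big|\le N^{O(1)} .
\]
H\"older's inequality and \eqref{eq:Hbound} give $\norm{\Psi_{j,v}}_4\le e^{O(L^2)}$.
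\end{proof}

\begin{remark}[Orientation]\label{rem:orient}
If $\omega_j=-1$, then the main term in \eqref{eq:oriented} is the $\ell$-th derivative in $v$ of $c_jS_j(\theta_j-v)$. For a sigmoidal neuron, the lemma therefore holds with $\theta_j$ replaced by $-\theta_j$, with $c_j$ replaced by $-c_j$, and with the activation $z\mapsto-\sigma_j(-z)$, which is of the same type. For ReLU we have $S_j(v)=S_j(-v)+v$ and $\ell\ge2$, so it holds with $\theta_j$ replaced by $-\theta_j$ and the same $c_j$. These replacements preserve \eqref{eq:window}. We write the rest of this section for $\omega_j=1$.
\end{remark}

We can now analyze the choice of parents. By \eqref{eq:tensor}, \eqref{eq:dirs}, \eqref{eq:leak} and $|\lambda_{i,k}|\le N^{O(1)}|c_i|$, the statistic in Step~2 equals $|\lambda_{j,k}|\pm\Gamma\alpha$. If $|c_j|\ge\gamma/\Lambda$, then $j\in J$ and $|\lambda_{j,k}|\ge\gamma\lambda_0/\Lambda$ for some $k$, so $j$ is tracked. Conversely, if $j$ is tracked and $c$ is the row of its parent, then $|\lambda_{j,k}|\ge\gamma\lambda_0/(4\Lambda)$ for some $k$. Hence
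\begin{equation}\label{eq:parent}
|c_j|\ge N^{-O(1)}\qquad\text{and}\qquad\rho_j\le\Gamma\alpha .
\end{equation}

\begin{lemma}[Learning the Slope]\label{lem:slope}
For a tracked $\tanh$ neuron $j$, we can use one epoch to compute $\hat\beta_j$ such that whp $|\hat\beta_j-\beta_j|\le\Gamma\alpha$.
\end{lemma}
\begin{proof}
Write $\beta=\beta_j$. Let $c$ and $\hat Y$ be the row and the surrogate of the parent, and define the entire functions
\[
\hat G(\tau)=\avg_{t\in I}\Psi_{j,L+\ii\tau}(u_t)\hat Y_t,\qquad G(\tau)=c_j\avg_{t\in I}S_j^{(\ell)}(\theta_{t,j}+L+\ii\tau).
\]
By Corollary~\ref{cor:measure}, Lemma~\ref{lem:isolate} and Markov's inequality, whp the mean of $|\hat G-G|$ over the circle $|\tau|=10\Lambda$ is at most $\Gamma\alpha$. Cauchy's formula then gives $|\hat G-G|\le\Gamma\alpha$ on all of $[0,5\Lambda]$. We establish two properties of $G$ on this interval.

First, $G$ nearly returns to its initial value at $\tau_*=\pi/\beta$. By Fact~\ref{fact:imag},
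\begin{equation}\label{eq:period}
|G(\tau_*)-G(0)|\le\frac{2\pi|c_j|}\beta\avg_{t\in I}\Big|\varphi^{(\ell)}\Big(\theta_{t,j}+L+\frac{\ii\pi}{2\beta}\Big)\Big|\le\Gamma e^{-\Omega(L^2)}\le\alpha .
\end{equation}
The second inequality uses Fact~\ref{fact:smooth} for $F=\one[z\le0]$, together with \eqref{eq:tail}.

Second, $G$ is close to a rotation. We have $\tanh(\beta z)=1-2e^{-2\beta z}+F(z)$ with $0\le F(z)\le2e^{-4\beta z}$ for all real $z$. So
\[
S_j^{(\ell)}(v)=-2e^{2\beta^2}(-2\beta)^\ell e^{-2\beta v}+\tilde F^{(\ell)}(v),
\]
and Fact~\ref{fact:smooth} gives $|\tilde F^{(k)}(v)|\le O(k!)e^{-4\beta\operatorname{Re}v}$ for $|\operatorname{Im}v|\le5\Lambda$. By \eqref{eq:window}, $\avg_te^{-4\beta\theta_{t,j}}=O(1)$ and $\avg_te^{-2\beta\theta_{t,j}}=\Omega(1)$. Therefore
\[
G(\tau)=g_0\big(e^{-2\ii\beta\tau}+E(\tau)\big),\qquad |E|,|E'|\le(\ell+1)!\,e^{O(\ell)}e^{-2\beta L}\le\frac1{1000\Lambda^2},
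\]
where the last step uses \eqref{eq:rules}. By \eqref{eq:parent}, $|g_0|\ge|c_j|e^{-O(\ell)-2\beta L}\ge1/\Gamma$.

Since $2\beta/\Lambda\in[2/\Lambda^2,2]$, the number $\beta_0=-\frac\Lambda2\arg(\hat G(1/\Lambda)/\hat G(0))$ is within one percent of $\beta$. The interval $[0.9\pi/\beta_0,1.1\pi/\beta_0]$ lies in $[0,5\Lambda]$ and contains $\tau_*$. On it we have $|e^{-2\ii\beta\tau}-1|\ge\beta|\tau-\tau_*|$ and $|E'|\le\beta/2$, so
\begin{equation}\label{eq:slope}
|G(\tau)-G(\tau_*)|\ge|g_0|\,\beta\,|\tau-\tau_*|/2 .
\end{equation}
Let $\hat\tau$ minimize $|\hat G(\tau)-\hat G(0)|$ over a grid of spacing $\alpha$ in this interval. By \eqref{eq:period} and $|G'|\le\Gamma$, the minimum is at most $\Gamma\alpha$. Hence $|G(\hat\tau)-G(\tau_*)|\le\Gamma\alpha$, and \eqref{eq:slope} gives $|\hat\tau-\tau_*|\le\Gamma\alpha$. Output $\hat\beta_j=\pi/\hat\tau$.
\end{proof}

\subsection{Measuring the State}

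We now bring the three types of neurons to a common form. For $v\in[-L,L]$, define a probe $\Theta_{j,v}$, an integer $q\ge1$ and a function $\Phi_j$ as follows, where $\tau$ is uniform on $[-\pi/(2\hat\beta_j),\pi/(2\hat\beta_j)]$.
\[
\begin{array}{l|ccc}
&\Theta_{j,v}&q&\Phi_j\\\hline
\text{tanh}&\frac12\E_\tau\operatorname{Re}\Psi_{j,v+\ii\tau}&\ell&\Phi\\
\text{unknown sigmoid}&\frac12\Psi_{j,v}&\ell&(1+S_j)/2\\
\text{ReLU}&\Psi_{j,v}&\ell-1&\Phi
\end{array}
\]
In each case, $\Phi_j$ is the distribution function of a centered $O(1)$-sub-Gaussian variable, and it is the smoothing of a function with values in $[0,1]$. The algorithm does not need to know $\Phi_j$. Define
\begin{equation}\label{eq:Pi}
\Pi_{j,v}=\int_{-L}^v\frac{(v-v')^{q-1}}{(q-1)!}\,\Theta_{j,v'}\,dv',\qquad \Xi_j=\int_{-L}^L\Pi_{j,v}\,dv-L\,\Pi_{j,L}.
\end{equation}

\begin{lemma}[Reading a Neuron]\label{lem:read}
Assume \eqref{eq:dirs}, and let $j\in J$ satisfy $|\hat\beta_j-\beta_j|\le\Gamma\alpha$. For $|v|\le L$, the probes $\Pi_{j,v}$ and $\Xi_j$ are tame, and their responses on the row $c$ of any current signal are bounded by $\Gamma$. If $|\theta_j|\le L/2$, then
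\[
\cR_c\Pi_{j,v}(\theta)=c_j\Phi_j(\theta_j+v)\pm\Gamma\alpha,\qquad
\cR_c\Pi_{j,L}(\theta)=c_j\pm\Gamma\alpha,\qquad
\cR_c\Xi_j(\theta)=c_j\theta_j\pm\Gamma\alpha .
\]
\end{lemma}
\begin{proof}
The kernels in \eqref{eq:Pi} have total mass at most $\Gamma$. So tameness and boundedness follow from Lemma~\ref{lem:isolate} and \eqref{eq:Sbound}. The same lemma gives
\[
\cR_c\Theta_{j,v}(\theta)=c_j\Phi_j^{(q)}(\theta_j+v)\pm\Gamma\alpha .
\]
For $\tanh$ this uses Fact~\ref{fact:imag}, and replacing $\hat\beta_j$ by $\beta_j$ costs $\Gamma\alpha$ by \eqref{eq:Sbound}. Taylor's formula with integral remainder now gives
\[
\cR_c\Pi_{j,v}(\theta)=c_j\Phi_j(\theta_j+v)-c_j\sum_{k<q}\Phi_j^{(k)}(\theta_j-L)\frac{(v+L)^k}{k!}\pm\Gamma\alpha .
\]
If $|\theta_j|\le L/2$, Fact~\ref{fact:smooth} gives $|\Phi_j^{(k)}(\theta_j-L)|\le O(k!)\,\Phi_j(1-L/2)\le k!\,e^{-\Omega(L^2)}$. This proves the first formula. The second follows because $\Phi_j(\theta_j+L)\ge1-e^{-\Omega(L^2)}$.

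For the third, let $\zeta$ have distribution function $\Phi_j$. The integral $\int_{-L}^L\one[\zeta\le\theta_j+v]\,dv$ lies in $[0,2L]$, and it equals $L+\theta_j-\zeta$ when $|\zeta|\le L/2$. Since $\zeta$ is centered and sub-Gaussian,
\[
\int_{-L}^L\Phi_j(\theta_j+v)\,dv=L+\theta_j\pm\Gamma e^{-\Omega(L^2)}.\qedhere
\]
\end{proof}

The algorithm replaces the integrals that define these probes by Riemann sums of mesh $\alpha$. The kernels and the responses of $\Psi_{j,v}$ are $\Gamma$-Lipschitz in the variables of integration. So this changes each response by at most $\Gamma\alpha$, and it preserves tameness.

\begin{proof}[Proof of Theorem~\ref{thm:stage}]
We proved the first claim just before \eqref{eq:parent}. The bounds on $\hat b_j$ and $\hat\beta_j$ are \eqref{eq:parent} and Lemma~\ref{lem:slope}. It remains to bound the error of the new surrogate.

Let $Y$ be the parent of a tracked neuron $j$, with row $c$ and surrogate $\hat Y$. By Corollary~\ref{cor:measure}, Lemma~\ref{lem:read} and \eqref{eq:tail}, whp $\hat c_j=c_j\pm\Gamma\alpha$. By \eqref{eq:parent}, the probe $\Psi=\Xi_j/\hat c_j$ is then tame, and for every $\theta$,
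\begin{equation}\label{eq:bias}
|\cR_c\Psi(\theta)-\theta_j|\le\Gamma\alpha+\Gamma(1+|\theta_j|)\,\one[|\theta_j|>L/2].
\end{equation}
Fix any such $\Psi$, and take $W$, $I$, $t_0$ as in Definition~\ref{def:surrogate}. Split the error into three parts:
\begin{align*}
W_t\big(\Psi(u_{t+1})\hat Y_{t+1}-\theta_{t+1,j}\big)
={}&W_t\Psi(u_{t+1})\,\big(\hat Y_{t+1}-Y_{t+1}\big)\\
&+W_t\big(\Psi(u_{t+1})Y_{t+1}-\cR_c\Psi(\theta_{t+1})\big)\\
&+W_t\big(\cR_c\Psi(\theta_{t+1})-\theta_{t+1,j}\big).
\end{align*}
For each part, we bound the conditional expectation of $\one_\cE$ times the magnitude of its average over $I$.

In the first part, $W_t\Psi(u_{t+1})$ is a fixed function of $u_{t-r},\dots,u_{t+1}$, and its norms factor by independence. The guarantee for $\hat Y$ on the window $I+1$ gives the bound $\alpha\norm\Psi_1\norm W_1+\alpha'\norm\Psi_2\norm W_2$.

For the second part, Lemma~\ref{lem:step} gives $N^{O(1)}T^{-1/3}\norm\Psi_4\norm W_2$.

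For the third part, \eqref{eq:bias}, Cauchy--Schwarz and \eqref{eq:tail} show that on $\cE$ the average is at most
\[
\Gamma\alpha\avg_{t\in I}|W_t|+\Gamma e^{-\Omega(L^2)}\Big(\avg_{t\in I}|W_t|^2\Big)^{1/2}.
\]
Its expectation is at most $\Gamma\alpha\norm W_1+e^{-L^2/C_0}\norm W_2$. In the bounded case the indicator in \eqref{eq:bias} vanishes on $\cE$, so the last term is absent.

Adding the three bounds, and using tameness and $T^{-1/3}\le\alpha'$, gives error $(\alpha_+,\alpha'_+)$ when $C_0$ is large enough.
\end{proof}

\section{From Surrogates to System Parameters}\label{sec:params}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We choose $(L_d,\alpha_d,\alpha_d')$ for $1\le d\le s+1$ so that each triple satisfies \eqref{eq:regime}, and so that the errors $\alpha_+,\alpha'_+$ of stage $d$ are at most $\alpha_{d+1},\alpha'_{d+1}$.

\medskip\noindent\textbf{The unsaturated case.}
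Take $L_*=O(\sqrt{\log N})$ such that $(Ne^L)^{C_0}\le e^{L^2/(2C_0)}$ for all $L\ge L_*$. Set
\[
L_d=(2C_0)^{s+1-d}L_*,\qquad\alpha_d=e^{-L_d^2/C_0},\qquad\alpha_d'=e^{-2C_0L_d^2}.
\]
Then $\alpha_+\le\sqrt{\alpha_d}\le\alpha_{d+1}$ and $\alpha_+'\le2e^{-4C_0L_{d+1}^2}\le\alpha'_{d+1}$. Condition \eqref{eq:regime} holds once $T\ge e^{6C_0L_1^2}$, which is a bound of the form $N^{c(\Lambda,s)}$.

\medskip\noindent\textbf{The bounded case.}
Take $L$ with $L^2=O(s\log N+s^2)$ and $L^2\ge C_0^2(s+1)(\log N+L)$. Set
\[
L_d=L,\qquad\alpha_d=(Ne^L)^{C_0(d-1)}e^{-L^2/C_0},\qquad\alpha_d'=e^{-C_0(s+2-d)L^2}.
\]
Then $\alpha_+=\alpha_{d+1}$ and $\alpha'_+=\alpha'_{d+1}$. Condition \eqref{eq:regime} holds once $T\ge e^{3C_0(s+1)L^2}$, which is a bound of the form $(2^sN)^{c(\Lambda)s^2}$.

\medskip\noindent\textbf{Reading the weights.}
If neuron $i$ is tracked and $|A_{ij}|\ge\gamma$, then the row of its signal has $|c_j|\ge\gamma/\Lambda$. By Theorem~\ref{thm:stage} and induction, stage $d$ tracks all of $V_d$. So, outside an event of probability $\delta/2$, on $\cE$ all $n$ neurons are tracked in stage $s$. Relabel the neurons to agree with the order found by the algorithm, and let $U=\diag(\omega_j)$.

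From now on, let $L,\alpha,\alpha'$ be the parameters with index $s+1$. All the estimates $\hat b_j,\hat\beta_j$ have error at most $\alpha$. So \eqref{eq:dirs} holds for every signal, with $J=[n]$ and $\rho_j=\alpha$. Rebuild the probes $\Pi_{j,v}$ from these estimates, using the new $L$. On a fresh epoch, measure every $\Pi_{j,L}$ on every current signal. By Corollary~\ref{cor:measure}, Lemma~\ref{lem:read}, Remark~\ref{rem:orient} and \eqref{eq:tail}, whp the result is within $\Gamma\alpha$ of $\omega_jc_j$ for sigmoidal networks, and of $c_j$ for ReLU networks.

The signal $\omega_i\theta_{t+1,i}$ has $c_j=\omega_iA_{ij}/\beta_i$, and we multiply its measurements by $\hat\beta_i$. Let $\hat B$ have rows $\hat\beta_j\hat b_j^\top$. For a sigmoidal network, we now have $UAU$, $UB$ and $CU$ to within $\Gamma\alpha\le1/N\le\epsilon$.

\medskip\noindent\textbf{Orienting ReLU neurons.}
For a ReLU network, we have $UA$, $UB$ and $C$ to within $\Gamma\alpha$, and it remains to find $U$. On the same epoch, measure the coordinates of $u$, which are tame probes for this type, on every signal. Let $M_j'$ be the $j$-th column of $\left[\begin{smallmatrix}C\\UA\end{smallmatrix}\right]$. By Fact~\ref{fact:stein} with $k=1$, whp the results form a matrix within $\Gamma\alpha$ of
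\[
\sum_jf_j\,M_j'(\omega_jb_j)^\top,\qquad\text{where }f_j=\omega_j\avg_{t\in I}\Phi(\theta_{t,j}).
\]
We know each matrix $M_j'(\omega_jb_j)^\top$ to within $\Gamma\alpha$. These matrices satisfy the orientation condition in Definition~\ref{def:well}, since sign changes do not affect it. Least squares therefore gives each $f_j$ to within $\Gamma\alpha$. By \eqref{eq:window}, $\avg_t\Phi(\theta_{t,j})=\Omega(1)$, so the sign of this estimate is $\omega_j$. We correct the estimates and the surrogates accordingly.

\medskip\noindent\textbf{The bias.}
We may now assume $U=I$. For sigmoidal networks, this amounts to reflecting the neurons with $\omega_j=-1$, which does not change the observations. If the network has bias $h$, then $x_{t+1}-h-A\,(S_j(\theta_{t,j}))_j$ is a martingale difference. By the argument of Lemma~\ref{lem:step}, on a fresh epoch whp
\[
h_i=\avg_{t\in I}x_{t+1,i}-\sum_jA_{ij}\avg_{t\in I}S_j(\theta_{t,j})\pm\Gamma\alpha .
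\]
We estimate the first average by $\hat\beta_i$ times the average of the $i$-th surrogate, using Definition~\ref{def:surrogate} with $W=1$. For the second, note that $S_j(\theta)$ equals
\[
2\,\E_\xi\Phi_j(\theta-\xi/\beta_j)-1,\qquad 2\Phi_j(\theta)-1,\qquad\text{or}\qquad\int_{-\infty}^0\Phi_j(\theta+v)\,dv
\]
for $\tanh$, unknown sigmoids and ReLU respectively, with $\xi$ as in Fact~\ref{fact:imag}. In the first formula, replace $\beta_j$ by $\hat\beta_j$ and clip the shift to $[-L,L]$. In the third, start the integral at $-L$. When $|\theta|\le L/2$, these changes cost at most $\Gamma\alpha$. Measure the corresponding combination of the probes $\Pi_{j,v}$ on the signal with the largest estimated $|c_j|$, and divide by the estimate of $c_j$, which has magnitude at least $\gamma/(2\Lambda)$. By Lemma~\ref{lem:read} and \eqref{eq:tail}, whp this determines $\avg_tS_j(\theta_{t,j})$, and hence $h$, to within $\Gamma\alpha\le\epsilon$.

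\medskip
The last two epochs fail with probability at most $\delta/2$. We used $3s+2\le5s$ epochs in all. Every tensor, grid and Riemann sum has size $\poly(N,1/\alpha_1)\le\poly(T)$, which gives the bound on the running time.
\end{proof}

\section{Sample Complexity Lower Bounds}

We show that each of the three structural assumptions is needed, even with unlimited computation.

\begin{theorem}\label{thm:lower}
Consider $\tanh$ networks with $m=1$, $\beta_j=1$, $\kappa\le2$, $\gamma\ge1/2$, constant $w_t=h$, and independent $z_t\sim N(0,1)$. An algorithm that recovers $A,B,C$ up to a signed permutation, with error $1/5$ and probability $2/3$, needs
\begin{enumerate}
\item $T=\Omega(4^s)$ on some network with $n=p=s$, $\ell=2$ and a $1$-bounded trajectory;
\item $T=\Omega(e^{4\Lambda})$ on some network with $n=p=s=1$, $\ell=2$ and a $\Lambda$-bounded trajectory;
\item $T=e^{\Omega(n^{2/3})}$ on some network with $n$ odd, $p=2$, $s=1$, $\ell=O(n^2\log n)$ and $x_t=0$, in which the lines spanned by the rows of $B$ make angles of at least $\pi/n$.
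\end{enumerate}
\end{theorem}
\begin{proof}
In each case we give two networks with the same initial state, whose parameters are at distance at least $1/2$ under every signed permutation. Suppose their noiseless outputs on the same input differ by at most $\eta$ in mean square at every step. Then the KL divergence between the two trajectories is at most $T\eta/2$. By Pinsker's inequality, distinguishing them requires $T=\Omega(1/\eta)$.

\emph{Observability.} Let $B=I$, $C=e_1^\top$ and $x_0=h=0$. Let $A_{j,j+1}=1/2$ for $j<s$, let $A_{ss}$ be either $0$ or $1/2$, and let all other entries be $0$. The two activities of neuron $s$ differ by at most $1/2$. Each edge halves the difference, since $\tanh$ is $1$-Lipschitz. So $\eta\le4^{-s}$.

\emph{Saturation.} Let $B=C=1$ and $x_0=\Lambda$, and let $(A,h)$ be either $(0,\Lambda)$ or $(1,\Lambda-1)$. In both networks $x_t\in[\Lambda-2,\Lambda]$, so $0\le1-a_t\le2e^{-2(\Lambda-2+u_t)}$. Hence $\eta=O(e^{-4\Lambda})$.

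\emph{Controllability.} Let $A=0$, $x_0=h=0$ and $b_j=(\cos\frac{2\pi j}n,\sin\frac{2\pi j}n)$. Let the entries of $C$ be either all $1$ or all $2$. The off-diagonal entries of $Q_\ell^\top Q_\ell$ have magnitude at most $\cos(\pi/n)^\ell$, so $\kappa\le2$ for some $\ell=O(n^2\log n)$. If $u_t$ has polar coordinates $(r,\phi)$, the outputs differ by $\sum_jf(\phi-2\pi j/n)$, where $f(\phi)=\tanh(r\cos\phi)$. The function $f$ has mean zero, so only its Fourier coefficients at nonzero multiples of $n$ contribute to this sum.

Recall that $|\tanh z|\le1$ when $|\operatorname{Im}z|\le\pi/4$. If $r\le n^{1/3}$, then $f$ is therefore analytic and bounded by $1$ on the strip $|\operatorname{Im}\phi|\le n^{-1/3}/2$. Its $k$-th Fourier coefficient is at most $e^{-|k|n^{-1/3}/2}$, and the sum is $O(ne^{-n^{2/3}/2})$. The event $r>n^{1/3}$ has probability $e^{-n^{2/3}/2}$, and the sum is always at most $n$. Hence $\eta=e^{-\Omega(n^{2/3})}$.
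\end{proof}

\appendix
\section{Networks that Satisfy the Assumptions}

\begin{lemma}[Unsaturated Networks]\label{lem:examples}
Suppose that $x_0=0$, that $\beta_j=\Theta(1)$ for all $j$, and that one of the following holds.
\begin{enumerate}
\item The neurons are sigmoidal, $A$ has width $O(1)$, and $\E[e^{w_{t,j}^2/\Lambda_0^2}\mid\cF_t]\le2$ for a constant $\Lambda_0$.
\item The neurons are ReLU, $A$ has width $O(1)$ and nonpositive entries, and $\norm{w_t}_\infty=O(1)$.
\item The neurons are $\tanh$, $\norm A\le1-\Omega(1)$, $\norm B=O(1)$ and $w_t=0$.
\end{enumerate}
Then for some $\Lambda=O(1)$, the trajectory is $\Lambda$-unsaturated with probability $1-O(n/T)$. In the first case, it is $O(1)$-bounded if $\norm{w_t}_\infty=O(1)$.
\end{lemma}
\begin{proof}
Fix $j$ and let $f(\theta)=e^{\theta^2/\Lambda^2}$. In the first case, $|\theta_{t+1,j}|=O(1+|w_{t,j}|)$, which also proves the last claim. In the second case, every state coordinate is bounded above by $O(1)$, so $0\le a_{t,i}\le O(1)+|\ip{b_i,u_t}|$ and $|\theta_{t+1,j}|\le O(1)+\sum_i|A_{ji}||\ip{b_i,u_t}|$. In both cases $\theta_{t+1,j}$ is $O(1)$-sub-Gaussian given $\cF_t$. So $\E[f(\theta_{t+1,j})^2\mid\cF_t]\le2$ for a large constant $\Lambda$. The conditional means of $f(\theta_{t+1,j})$ are then at most $\sqrt2$, and Chebyshev's inequality for martingales gives $\Pr[\avg_tf(\theta_{t,j})>2]=O(1/T)$.

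In the third case, the map from the input sequence to the state sequence is odd, and it is Lipschitz in the Euclidean norm with constant $\norm B/(1-\norm A)=O(1)$. So each $\theta_{t,j}$ is centered and $O(1)$-sub-Gaussian. For a large constant $\Lambda$ we get $\E f(\theta_{t,j})\le\sqrt2$ and $\E f'(\theta_{t,j})^2=O(1)$. The Gaussian Poincar\'e inequality bounds the variance of $\avg_tf(\theta_{t,j})$ by $O(T^{-2})\sum_t\E f'(\theta_{t,j})^2=O(1/T)$, and we apply Chebyshev's inequality again. A union bound over $j$ completes the proof.
\end{proof}

\begin{remark}
For unknown sigmoids, multiplying the amplitude of the input by $\rho\ge1$ is equivalent to dividing $A$, $w_t$, $x_t$ and $\xi_j$ by $\rho$. So an experimenter who can choose the amplitude can meet the width condition for \emph{every} matrix $A$, at the price of replacing $\gamma$ by $\gamma/(nR)$.
\end{remark}

\begin{corollary}[Smoothed Networks]\label{cor:smoothed}
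Fix $\ell\ge2$ and $\Lambda_0\ge1$, and let $n\le\binom{p+\ell-1}\ell$. Take a $\tanh$ network as in the first case of Lemma~\ref{lem:examples}, with $1/\Lambda_0\le\beta_j\le\Lambda_0$, weights bounded by $R$, and admissible disturbances. Add independent $N(0,\varsigma^2)$ noise to the entries of $B$ and $C$, where $0<\varsigma\le\delta/(2\Lambda_0np)$. With probability $1-O(\delta)$, Algorithm~\ref{alg:main} learns the perturbed network to error $\epsilon$, with trajectory length and running time $\poly(n,m,p,R,1/\varsigma,1/\epsilon)$.
\end{corollary}
\begin{proof}
With probability $1-O(\delta)$, the rows of $B$ have norms in $[1/(2\Lambda_0),2\Lambda_0]$, the entries of $C$ are polynomially bounded, and $|C_{1j}|\ge\varsigma\delta/n$ for all $j$. So we may take $s=1$ and $\gamma=\varsigma\delta/n$.

Fix $j$ and condition on the other rows of $B$. The symmetric tensors of order $\ell$ form a space of dimension at least $n$. So there is a unit symmetric tensor $P$ orthogonal to $b_i^{\otimes\ell}$ for all $i\ne j$. Write the $j$-th row as $\bar b+\varsigma g$, with $g$ standard Gaussian. The polynomial $f(g)=\ip{P,(\bar b+\varsigma g)^{\otimes\ell}}$ has top Hermite component $\varsigma^\ell\ip{P,H_\ell(g)}$, so $\norm f_2\ge\varsigma^\ell$. The Carbery--Wright inequality \cite{CW01} states that $\Pr[|f|\le\eta\norm f_2]=O(\ell\eta^{1/\ell})$ for every nonzero polynomial of degree at most $\ell$ in Gaussian variables. Take $\eta=(\delta/n)^\ell$. Then with probability $1-O(\delta)$, every column of $Q_\ell$ is at distance $\Omega((\varsigma\delta/n)^\ell)$ from the span of the others. The least singular value is at least this distance divided by $\sqrt n$, so $\kappa=\poly(n/\varsigma)$. Now apply Lemma~\ref{lem:examples} and Theorem~\ref{thm:main}(a).
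\end{proof}

\end{document}
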